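\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}

\title{Finiteness of pluricanonical representations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

1. \emph{Introduction.}
\smallskip

Let $k$ be an algebraically closed field and $X$ a smooth projective $k$-variety. The action of the group $\Bir(X)$ of birational self-maps on $H^0(X,mK_X)$ is called the $m$-th \emph{pluricanonical representation} of $X$. Over $\mathbf{C}$ its image is finite, by a theorem of Nakamura--Ueno and Deligne (\cite{ueno} 14.10). The extension to log canonical pairs with a good minimal model (\cite{FG}, \cite{HX}, \cite{FX}) is the basis of the gluing arguments for semi-log canonical abundance begun in \cite{fujino}. These proofs use integration or Hodge theory.

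In characteristic $p$, finiteness has been proved by Qin for log canonical surfaces with nef log canonical divisor when $p>42$ (\cite{qin} 1.4). In dimension $\leq 3$, Merici, R\"{u}lling and Saito have shown that $\Bir(X)$ acts quasi-unipotently on the groups $H^i(X,\cO_X)$ (\cite{MRS}, Corollary 1). We prove the following, in every dimension and for every $p$ (4.1):
\smallskip

\emph{Suppose that $k$ has characteristic $p>0$. Let $D$ be a simple normal crossing divisor on $X$ and $W$ any subspace of $H^0(X,m(K_X+D))$. Then the birational self-maps of $X$ which preserve $W$ act on $W$ through a finite group.}
\smallskip

For $D=0$ this gives the theorem of Nakamura--Ueno--Deligne in characteristic $p$. It also gives finiteness for every projective log canonical pair that has a log resolution, without any nefness or abundance hypothesis (4.2). A log resolution exists in dimension $\leq 3$. For singular pairs of higher dimension it is an assumption that we have not been able to remove.

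The proof bounds the height and the degree of the matrix coefficients. The height is bounded in \S 2 by a non-archimedean Cauchy estimate. The bound on the degree rests on \S 3, where we describe $\Bir(X)$ in any characteristic when $K_X$ is pseudo-effective. In characteristic zero, descriptions of this kind are due to Hanamura \cite{hanamura} and Prokhorov--Shramov \cite{PS}; ours uses no minimal model theory. It shows that \emph{$\Bir(X)$ is Jordan when $X$ is not uniruled} (3.3). This answers a question of Chen and Shramov (\cite{CS} 14.1), who treated surfaces, for all varieties with a smooth projective model. The two bounds are combined in \S 4.
\smallskip

2. \emph{Log discrepancies, residues, terminal models and heights.}
\smallskip

The characteristic of $k$ is arbitrary until \S 4. Let $X$ be a smooth projective variety of dimension $n$ and $F=k(X)$. An $m$-\emph{form} is an element of $(\Omega^n_{F/k})^{\otimes m}$. For a $\Q$-divisor $\Delta$, we write $H^0(X,m(K_X+\Delta))$ for the space of $m$-forms $\eta$ with $\eta=0$ or $\dv\eta+m\Delta\geq 0$.

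A \emph{divisor over} $X$ is the normalized valuation $v$ of $F$ given by a prime divisor on a normal variety birational to $X$. We identify the prime divisors of $X$ with their valuations and call the other $v$ \emph{exceptional}. We write $k(v)$ for the residue field, $\ord_v\eta$ for the order of a form, and $v(\Theta)$ for the multiplicity along $v$ of the pull-back of a $\Q$-divisor $\Theta$. The \emph{log discrepancy} $a_\Delta(v)$ is defined by the identity
\[\tfrac1m\ord_v\eta=v\big(\tfrac1m\dv\eta+\Delta\big)+a_\Delta(v)-1,\tag{$*$}\]
where $\eta$ is any non-zero $m$-form. For $g\in\Bir(X)$, let $g(v)$ be the valuation $f\mapsto v(g^*f)$. Thus $\ord_{g(v)}\eta=\ord_v\,g^*\eta$. We say that $g$ \emph{contracts} a prime divisor $P$ of $X$ if $g(P)$ is exceptional.
\smallskip

{\bf Lemma 2.1.} --- \emph{Let $\Delta$ have simple normal crossing support and let $Z$ be the centre of $v$ on $X$. Let $x_1,\dots,x_c$ be a regular system of parameters of $\cO_{X,Z}$ which includes equations of the components of $\Delta$ through $Z$, and let $d_i$ be the coefficient of $\{x_i=0\}$ in $\Delta$.}

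\emph{Then $a_\Delta(v)\geq\sum_i(1-d_i)\,v(x_i)$.}

\begin{proof} Let $y_1,\dots,y_{n-c}\in\cO_{X,Z}$ lift a separating transcendence basis of $k(Z)$ and put $dy=dy_1\wedge\dots\wedge dy_{n-c}$. The form $\dlog x_1\wedge\dots\wedge\dlog x_c\wedge dy$ has at most a simple pole along $v$. Apply $(*)$ to it.
\end{proof}

If $\ord_v\eta\geq -m$, the $m$-form $\eta$ has a Poincar\'{e} residue $\Res_v\eta$. This is an $m$-form of $k(v)$, and it vanishes exactly when $\ord_v\eta>-m$.

Let $D$ be a reduced simple normal crossing divisor. For a component $S$ of $D$, the map $\Res_S$ sends $H^0(X,m(K_X+D))$ to $H^0(S,m(K_S+D_S))$, where $D_S=(D-S)|_S$. A \emph{stratum} of $D$ is an irreducible component $Z$ of an intersection of $c\geq 1$ components of $D$. For each stratum fix $x_i$, $y_j$ as in (2.1). Every $\eta\in H^0(X,m(K_X+D))$ can be written
\[\eta=f\cdot(\dlog x_1\wedge\dots\wedge\dlog x_c\wedge dy)^{\otimes m},\qquad f\in\cO_{X,Z}.\]
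With indeterminates $u_2,\dots,u_c$, put
\[F_Z=k(Z)(u_2,\dots,u_c),\quad r_Z(\eta)=f|_Z\cdot(\dlog u_2\wedge\dots\wedge\dlog u_c\wedge dy|_Z)^{\otimes m}.\]
Other choices of $x_i$, $y_j$ change the map $r_Z$ at most by a sign.
\smallskip

{\bf Lemma 2.2.} --- \emph{Suppose that $a_D(v)=0$.}

\emph{Then the centre $Z$ of $v$ is a stratum. Moreover, there are a $k$-isomorphism $F_Z\to k(v)$ and a sign $\epsilon$ such that $r_Z(\eta)$ is carried to $\epsilon\,\Res_v\eta$ for all $\eta\in H^0(X,m(K_X+D))$.}

\begin{proof} The first assertion follows from (2.1). For the second we use Zariski's process of blowing up the centre, arguing by induction on the positive integer $a_0(v)$. The case $c=1$ is clear.

Let $c\geq 2$. Let $X'$ be the blow-up of $Z$ and $D'$ the reduced total transform of $D$. Then $K_{X'}+D'$ is the pull-back of $K_X+D$, so the hypothesis and the space of forms are unchanged, while $a_0(v)$ decreases. The centre $Z'$ of $v$ on $X'$ is a stratum which dominates $Z$.

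Number the $x_i$ so that $v(x_1)$ is minimal, and so that among the functions $x_1'=x_1$, $x_i'=x_i/x_1$ $(i\geq 2)$ those vanishing on $Z'$ are $x'_1,\dots,x'_{c'}$. Then $k(Z')$ is the purely transcendental extension $k(Z)(x'_{c'+1},\dots,x'_c)$, and
\[\dlog x_1\wedge\dots\wedge\dlog x_c=\dlog x'_1\wedge\dots\wedge\dlog x'_c.\]
Hence $(F_{Z'},r_{Z'})$ is isomorphic to $(F_Z,\pm r_Z)$, and the induction hypothesis applies.
\end{proof}

For a non-zero finite-dimensional space $W$ of $m$-forms, put
\[a_W(v)=1+\tfrac1m\min_{\eta\in W}\ord_v\eta,\qquad \Delta_W=\sum_{P\subset X}\max(0,1-a_W(P))\,P.\]
Then $W\subset H^0(X,m(K_X+\Delta_W))$, so $a_W\geq a_{\Delta_W}$ by $(*)$. The next lemma is a form of \cite{KM} 2.36.
\smallskip

{\bf Lemma 2.3.} --- \emph{Suppose that $\Delta_W$ has simple normal crossing support and coefficients $<1$.}

\emph{Then, on a smooth projective variety obtained from $X$ by a sequence of blow-ups, the divisor $\Delta_W$ has smooth support and coefficients $<1$.}

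\begin{proof} Write $\Delta_W=\sum d_iD_i$. Among the components of the intersections $D_i\cap D_j$, $i\neq j$, blow up one for which $d_i+d_j$ is maximal. The new divisor has coefficient at most $\max(0,d_i+d_j-1)<\min(d_i,d_j)$. So each new pairwise intersection has a smaller sum of coefficients, and the number of those with the maximal sum drops. As all coefficients lie in $\frac1m\mathbf{Z}\cap(0,1)$, the process ends.
\end{proof}

Birationally invariant non-archimedean norms on pluricanonical forms are studied in \cite{temkin}, and invariant lattices are the tool of \cite{MRS}. We need an elementary estimate of this kind which is uniform in the absolute value.
\smallskip

{\bf Lemma 2.4.} --- \emph{Let $D$ be a reduced simple normal crossing divisor and $\eta_1,\dots,\eta_s$ a basis of a subspace $W$ of $H^0(X,m(K_X+D))$.}

\emph{Then there is a finite set $\Sigma\subset k$ with the following property. If $g\in\Bir(X)$ satisfies $g^*\eta_i=\sum_l z_{il}\eta_l$ with $z_{il}\in k$, then}
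\[|z_{il}|\leq\max_{c\in\Sigma}|c|\]
\emph{for every non-archimedean absolute value $|\cdot|$ on $k$.}

\begin{proof} We first make three choices, independent of $g$ and of $|\cdot|$.
\smallskip

i) Call a form $(\dlog f_1\wedge\dots\wedge\dlog f_n)^{\otimes m}$ with $f_i\in F^*$ a \emph{monomial}. At each closed point, $\cO_X(m(K_X+D))$ is generated by the product of a regular function and a monomial. So on an affine open set its sections are sums of such products. Embed $X$ in a projective space with coordinates $T_j$, none of which vanishes identically on $X$. For all $i,j$ choose a finite expression
\[\eta_i=\sum_\mu Q_{ij\mu}(T/T_j)\,\theta_{ij\mu},\]
where the $Q_{ij\mu}$ are polynomials over $k$ and the $\theta_{ij\mu}$ are monomials.
\smallskip

ii) Let $t_1,\dots,t_n$ be local parameters at a closed point $x\notin D$. Put $\theta_0=(\dlog t_1\wedge\dots\wedge\dlog t_n)^{\otimes m}$ and $\eta_l=w_l\theta_0$, so that $w_l\in\cO_{X,x}$. Choose an affine neighbourhood $U$ of $x$ on which the $t_i$ and $w_l$ are regular. Write $\cO(U)=k[t,y]$, where $y=(y_j)$ is a finite family in the square of the maximal ideal of $x$. Then $y_j=P_j(t,y)$ for polynomials $P_j$ having no terms of degree $<2$.
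\smallskip

iii) The expansions of the $w_l$ in $k[[t]]$ are linearly independent. So there are an integer $q$ and constants $c_{l\nu}$ such that, whenever $\sum_l z_lw_l=\sum_\nu b_\nu t^\nu$ with $z_l\in k$, one has $z_l=\sum_{|\nu|\leq q}c_{l\nu}b_\nu$.
\smallskip

Now fix $|\cdot|$. Let $C_1$ be the largest absolute value of a coefficient of the $Q_{ij\mu}$. Let $C_2$ be the maximum of $1$ and the absolute values of the coefficients of the $P_j$. Let $C_3=\max|c_{l\nu}|$.

By induction on $|\nu|$, the equations $y_j=P_j(t,y)$ show that the coefficient of $t^\nu$ in $y_j$ has absolute value at most $C_2^{|\nu|-1}$. Hence, for $0<r<1/C_2$, the ring $\cO(U)$ embeds in the ring of series $\sum b_\nu t^\nu$ with $|b_\nu|r^{|\nu|}\to 0$. The Gauss norm $\max|b_\nu|r^{|\nu|}$ of that ring is multiplicative, so it induces an absolute value $\|\cdot\|$ on $F$ which extends $|\cdot|$. The derivations $t_i\,\partial/\partial t_i$ do not increase it. Therefore $\|\theta/\theta_0\|\leq 1$ for every monomial $\theta$.

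Choose $j$ such that $\|g^*(T_{j'}/T_j)\|\leq 1$ for all $j'$. The pull-back of a monomial by $g$ is a monomial, so i) gives
\[\Big\|\sum_l z_{il}w_l\Big\|=\|g^*\eta_i/\theta_0\|\leq C_1.\]
By iii), $|z_{il}|\leq C_1C_3r^{-q}$. Letting $r$ tend to $1/C_2$ gives $|z_{il}|\leq C_1C_3C_2^q$. This bound is the largest absolute value in a finite set of products of the chosen constants, which we take for $\Sigma$.
\end{proof}

3. \emph{Birational self-maps of terminal pairs. The Jordan property.}
\smallskip

{\bf Definition 3.1.} --- \emph{A smooth terminal pair $(X,\Delta)$ consists of a smooth projective variety $X$ and a $\Q$-divisor $\Delta$, possibly zero, with smooth support and with coefficients in $(0,1)$. We denote by $G(X,\Delta)$ the group of $g\in\Bir(X)$ such that $g(P)=P$ for every component $P$ of $\Delta$.}
\smallskip

Thus $G(X,0)=\Bir(X)$. Let $d(v)$ be the coefficient of $v$ in $\Delta$ if $v$ is a component of $\Delta$, and $0$ otherwise. The function $d$ is invariant under $G(X,\Delta)$. Put $\delta=1-\max_v d(v)>0$.

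By (2.1), $a_\Delta(v)\geq 1+\delta$ for exceptional $v$. So if $\eta$ is a non-zero $l$-form, $M$ is a $\Q$-divisor and $\Theta=\frac1l\dv\eta+\Delta+M$, then $(*)$ gives
\[\tfrac1l\ord_v\eta\ \geq\ \begin{cases} v(\Theta)-v(M)-d(v)&\text{for all }v,\\ v(\Theta)-v(M)+\delta&\text{for exceptional }v.\end{cases}\tag{$**$}\]
In particular $V_m=H^0(X,m(K_X+\Delta))$ is the space of $m$-forms with $\ord_v\eta\geq -m\,d(v)$ for all $v$. Hence $G(X,\Delta)$ acts on $V_m$.
\smallskip

{\bf Theorem 3.2.} --- \emph{Let $(X,\Delta)$ be a smooth terminal pair with $K_X+\Delta$ pseudo-effective, and let $G=G(X,\Delta)$.}

\emph{Then there are an abelian variety $B$ acting faithfully on a projective variety birational to $X$, a finitely generated abelian group $\Lambda$, and a homomorphism $G\to\Aut(\Lambda)$ with kernel $G_0$, such that }:

\emph{a) $B(k)$ is a normal subgroup of $G$ and a subgroup of finite index of $G_0$.}

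\emph{b) $B(k)$ acts trivially on every $V_m$.}

\emph{c) $B=0$ if the Albanese variety of $X$ is zero.}
\smallskip

A group is \emph{Jordan} if there is a constant $J$ such that each of its finite subgroups has a normal abelian subgroup of index $\leq J$.
\smallskip

{\bf Corollary 3.3.} --- \emph{Let $X$ be a smooth projective variety which is not uniruled or, more generally, has $K_X$ pseudo-effective.}

\emph{Then $\Bir(X)$ is Jordan, and its finite subgroups have bounded order if the Albanese variety of $X$ is zero. In particular, $\Bir(X')$ is Jordan for every non-uniruled variety $X'$ of dimension $\leq 3$.}
\smallskip

From here through (3.7) we keep the hypotheses of (3.2). Fix an effective very ample divisor $H$. For each rational $\varepsilon>0$ there is an effective $\Q$-divisor $\Theta\sim_\Q K_X+\Delta+\varepsilon H$. Every $\Q$-divisor in this class has the form $\frac1l\dv\eta+\Delta+\varepsilon H$.

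Let $\alpha:X\to A$ be the Albanese morphism. Rational maps from $X$ to abelian varieties are morphisms, so each $g\in\Bir(X)$ induces an automorphism $\bar g$ of the variety $A$ with $\alpha g=\bar g\alpha$. A $\Q$-divisor is \emph{effective over} an open set $U\subset A$ if its restriction to $\alpha^{-1}(U)$ is effective.

Let $\cC$ be the set of prime divisors of $X$ which are contracted by some element of $G$. We show that they lie in the negative part of $K_X+\Delta$, in the sense of \cite{nakayama}, even over $A$. Removing them will play the part of N\'{e}ron's passage to $\omega$-minimal components (\cite{BLR} 4.3) and of the quasi-minimal models of \cite{PS}.
\smallskip

{\bf Lemma 3.4.} --- \emph{For each $P\in\cC$ there is a constant $c_P\geq 0$ such that}
\[\mult_P\Theta\geq\delta-c_P\,\varepsilon\]
\emph{whenever $\varepsilon>0$ is rational and $\Theta\sim_\Q K_X+\Delta+\varepsilon H$ is effective over an open set $U$ meeting $\alpha(P)$. Moreover, $\cC$ is finite.}

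\begin{proof} Choose $g\in G$ with $w=g(P)$ exceptional. For a prime divisor $Q$ of $X$ put $v_Q=g^{-1}(Q)$. The sum $H'=\sum_Q v_Q(H)\,Q$ is finite and depends only on $g$.

Write $\Theta=\frac1l\dv\eta+\Delta+\varepsilon H$ and $\eta=g^*\eta'$. If $Q$ meets $\alpha^{-1}(\bar gU)$, then the centre of $v_Q$ meets $\alpha^{-1}(U)$, so $v_Q(\Theta)\geq 0$. By $(**)$,
\[\tfrac1l\ord_Q\eta'=\tfrac1l\ord_{v_Q}\eta\geq-\varepsilon v_Q(H)-d(Q).\]
Thus $\frac1l\dv\eta'+\Delta+\varepsilon H'$ is effective over $\bar gU$. The centre of $w$ meets $\alpha^{-1}(\bar gU)$, so the second line of $(**)$ yields
\[\mult_P\Theta\geq\tfrac1l\ord_P\eta=\tfrac1l\ord_w\eta'\geq\delta-\varepsilon\,w(H').\]
Take $c_P=w(H')$.

Let $P_1,\dots,P_r\in\cC$ be distinct. Taking $\Theta$ effective, we get
\[\sum_i(\delta-c_{P_i}\varepsilon)\leq(K_X+\Delta+\varepsilon H)\cdot H^{n-1}.\]
As $\varepsilon\to 0$, this gives $r\delta\leq(K_X+\Delta)\cdot H^{n-1}$.
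\end{proof}

Put $E=\sum_{P\in\cC}P$ and $X^\circ=X-E$. The prime divisors of $X^\circ$ are the $v$ such that no $g(v)$, $g\in G$, is exceptional. So $G$ permutes them, and they include the components of $\Delta$. For a divisor $L$ on $X$ put
\[\cF_L=(\alpha|X^\circ)_*\,\cO_{X^\circ}(L).\]

{\bf Lemma 3.5.} --- \emph{One has $\cF_L=\alpha_*\cO_X(L+bE)$ for all large $b$. In particular $\cF_L$ is coherent.}

\begin{proof} Fix a rational $\varepsilon>0$ with $2c_P\varepsilon<\delta$ for all $P\in\cC$. Fix an effective $\Theta\sim_\Q K_X+\Delta+\varepsilon H$; by (3.4) it contains every $P\in\cC$. Fix $t_0>0$ such that $\varepsilon H-tL$ is ample for $0\leq t\leq t_0$.

Let $f$ be a non-zero section of $\cF_L$ over $U$ and put $M=\dv f+L$. The components of $M$ which meet $\alpha^{-1}(U)$ and have negative coefficient belong to $\cC$. Suppose that there is one, and let $t$ be the largest number such that $\Theta+tM$ is effective over $U$. Then $t$ is rational and positive, and $\Theta+tM$ has multiplicity zero along some $P\in\cC$ which meets $\alpha^{-1}(U)$.

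If $t\leq t_0$, choose an effective $\Theta_1\sim_\Q\varepsilon H-tL$ not containing $P$. Then $\Theta+tM+\Theta_1\sim_\Q K_X+\Delta+2\varepsilon H$ is effective over $U$ and has multiplicity zero along $P$, contrary to (3.4). So $t>t_0$. Hence $M+bE$ is effective over $U$ as soon as $b\geq\max_{P\in\cC}\mult_P\Theta/t_0$.
\end{proof}

{\bf Lemma 3.6.} --- \emph{Let $R=\mathbf{G}_a$ or $\mathbf{G}_m$ act faithfully on a variety birational to $X$. Then $R(k)$ is not contained in $G$.}

\begin{proof} Suppose that it is, and let $F_0\subset F$ be the field of invariants. In any characteristic one has $F=F_0(x)$ with $x$ transcendental over $F_0$ (\cite{popov}, Theorem 1 and no.\ 6). The closed points $Q$ of $\mathbf{P}^1_{F_0}$ are divisors over $X$, and $R(k)$ embeds in $\mathrm{PGL}_2(F_0)$.

The infinite group $R(k)$ preserves each of the finitely many $Q$ with $d(Q)>0$. It acts on their residue fields through finite groups, so some element $\neq 1$ acts trivially on all of these fields. The fixed scheme of that element in $\mathbf{P}^1_{F_0}$ has degree $2$ and contains all these points. Since $d(Q)<1$, it follows that $\sum_Q d(Q)\deg Q<2$.

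For rational $\varepsilon>0$ choose an $l$-form $\eta$ with $\frac1l\dv\eta+\Delta+\varepsilon H\geq 0$. Write $\eta=f\cdot(dx\wedge\eta_0)^{\otimes l}$, with $\eta_0$ a differential form of top degree of $F_0/k$. This shows that $\sum_Q\ord_Q\eta\cdot\deg Q=-2l$. By $(**)$,
\[2\leq\sum_Q d(Q)\deg Q+\varepsilon\sum_Q Q(H)\deg Q.\]
The last sum is finite and independent of $\varepsilon$, so this is false for small $\varepsilon$.
\end{proof}

3.7. \emph{Proof of} (3.2).
\smallskip

--- \emph{The group $\Lambda$ }:
\smallskip

Put $N=\Pic(X^\circ)/\alpha^*\Pic^0(A)$. As $\alpha^*\Pic^0(A)$ is the group of algebraically trivial line bundles on $X$, the group $N$ is a quotient of the N\'{e}ron--Severi group and is finitely generated.

The group $G$ acts on the divisors of $X^\circ$, compatibly with linear equivalence, and $g^*\alpha^*=\alpha^*\bar g^*$. So it acts on $N$. It acts on $\mathrm{End}(A)$ by composition with the linear part of $\bar g$. Put $\Lambda=N\oplus\mathrm{End}(A)$. Then $G_0$ consists of the $g$ which act trivially on $N$ and for which $\bar g$ is a translation.
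\smallskip

--- \emph{The models $Y_L$ }:
\smallskip

If $\cF_L\neq 0$, evaluation defines a rational map $\varphi_L:X\dashrightarrow\mathbf{P}(\cF_L)$ over $A$. Let $Y_L$ be the closure of its image. It is a projective variety by (3.5).

Replacing $L|X^\circ$ by a divisor linearly equivalent to $L+\alpha^*M$ replaces $\cF_L$ by $\cF_L\otimes M$. This twists $\cO(1)$ by $M$ and does not change $(Y_L,\varphi_L)$. So $(Y_L,\varphi_L)$ depends only on the class $[L]\in N$. For $g\in G$, the map $f\mapsto g^*f$ identifies $\bar g^*\cF_L$ with $\cF_{g^*L}$. It thus gives an isomorphism $Y_{g^*L}\to Y_L$ over $\bar g$ which carries $\varphi_{g^*L}$ to $\varphi_L\, g$.

Put $Y=Y_H$. The sections of $\cF_H$ are regular sections of $\cO(H)$ on open subsets of $X^\circ$, and they include $H^0(X,H)$. So $\varphi_H$ identifies $X^\circ$ with a dense open subset of $Y$. We obtain:
\smallskip

$(\dagger)$ \emph{If $g\in G$ and $[L]=g^*[H]$, then $\varphi_L$ is birational and $\varphi_H\,g\,\varphi_L^{-1}$ is an isomorphism from $Y_L$ onto $Y$.}
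\smallskip

--- \emph{The group $B$ }:
\smallskip

Let $\Delta_i$ be the components of $\Delta$ and $\Delta_i^Y$ the closure of $\Delta_i\cap X^\circ$ in $Y$. Let $\cG$ be the closed subgroup scheme of the automorphism scheme of $Y$ which stabilizes each $\Delta_i^Y$. It is locally of finite type over $k$. We have $\cG(k)\subset G$, and $G_0\subset\cG(k)$ by $(\dagger)$.

Let $\mathcal{L}$ be the twist of $\cO_Y(1)$ by a sufficiently ample line bundle on $A$. Then $\mathcal{L}$ is ample, and $g^*\mathcal{L}$ is algebraically equivalent to $\mathcal{L}$ for $g\in G_0$. So the graphs of the elements of $G_0$ all have the same Hilbert polynomial with respect to $\mathcal{L}\boxtimes\mathcal{L}$. Hence $G_0$ meets only finitely many components of $\cG$.

Put $B=(\cG^0)_{\mathrm{red}}$. By (3.6) it contains neither $\mathbf{G}_a$ nor $\mathbf{G}_m$, so by Chevalley's theorem it is an abelian variety.
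\smallskip

--- \emph{Proof of a), b), c) }:
\smallskip

The group $B(k)$ is divisible and $\Aut(\Lambda)$ is residually finite, so $B(k)\subset G_0$. The index is finite by the previous step. Being divisible, $B(k)$ is the smallest subgroup of finite index of $G_0$, hence is normal in $G$. This proves a).

Let $Y'$ be the smooth locus of $Y$ and $\Delta^Y=\sum d(\Delta_i)\Delta_i^Y$. By the description of $V_m$ after $(**)$, each $\eta\in V_m$ is a section of the line bundle $\omega_{Y'}^{\otimes m}(\lfloor m\Delta^Y\rfloor)$, on which $B$ acts. For $y\in Y'(k)$, the map $b\mapsto(b^*\eta)(y)$ is a morphism from $B$ to an affine line, so it is constant. This proves b).

If $A=0$, then $\cO_Y(1)$ is very ample and $G_0$ preserves its isomorphism class. So $B$ lies in a linear algebraic group and is trivial.
\begin{flushright}
$\square$
\end{flushright}

3.8. \emph{Proof of} (3.3).
\smallskip

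If $K_X$ is not pseudo-effective, it is negative on a covering family of curves, by the duality between pseudo-effective divisors and movable curves, which holds in every characteristic (\cite{FL}; \cite{das} \S 5). Then $X$ is uniruled by \cite{MM}. So in all cases (3.2) applies with $\Delta=0$.

By Minkowski's theorem the finite subgroups of $\Aut(\Lambda)$ have order at most some constant $J_0$. A finite subgroup of $\Bir(X)$ therefore meets $B(k)$ in a normal abelian subgroup of index at most $J_0\cdot[G_0:B(k)]$. This subgroup is trivial if $A=0$. Finally, every variety of dimension $\leq 3$ has a smooth projective model \cite{CP}.
\begin{flushright}
$\square$
\end{flushright}

4. \emph{Pluricanonical representations in characteristic $p$.}
\smallskip

From now on $k$ has characteristic $p>0$, and $m\geq 1$ is arbitrary.
\smallskip

{\bf Theorem 4.1.} --- \emph{Let $X$ be a smooth projective variety, $D$ a reduced simple normal crossing divisor on $X$, and $W$ a subspace of $H^0(X,m(K_X+D))$. Let $\Gamma$ be the group of $g\in\Bir(X)$ such that $g^*W=W$.}

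\emph{Then $\Gamma$ acts on $W$ through a finite group.}
\smallskip

The condition on the poles is needed, as the form $dx$ on $\mathbf{P}^1$ shows.

Let $X$ be normal and projective and $\Delta$ a $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. Formula $(*)$ still defines $a_\Delta$, and $(X,\Delta)$ is \emph{log canonical} if $a_\Delta\geq 0$. The group $\Bir(X,\Delta)$ of crepant, or $B$-birational, self-maps consists of the $g\in\Bir(X)$ which preserve the function $a_\Delta$.
\smallskip

{\bf Corollary 4.2.} --- \emph{Each of the following actions factors through a finite group }:

\emph{a) That of $\Bir(X)$ on $H^0(X,mK_X)$, for $X$ smooth and projective.}

\emph{b) That of $\Bir(X,\Delta)$ on $H^0(X,m(K_X+\Delta))$, for a projective log canonical pair $(X,\Delta)$ which has a projective log resolution, and in particular for every projective log canonical pair of dimension $\leq 3$.}

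\emph{c) That of the proper birational self-maps of $X-D$ on $H^0(X,m(K_X+D))$, for $(X,D)$ as in $(4.1)$.}
\smallskip

We begin with the terminal case.
\smallskip

{\bf Proposition 4.3.} --- \emph{Let $(X,\Delta)$ be a smooth terminal pair. Then $G=G(X,\Delta)$ acts on $V_m$ through a finite group.}

\begin{proof} We may assume that $V_m\neq 0$. Then $K_X+\Delta$ is pseudo-effective, and we use the notation of (3.7). Fix a basis of $V_m$ and let $\rho(g)$ be the matrix of $g^*$. Let $\Sigma$ be the set given by (2.4) for this basis, with $D$ the support of $\Delta$.

Choose a subfield $k_0\subset k$, finitely generated over $\mathbf{F}_p$ and containing $\Sigma$, over which the following are defined: $X$, $H$, the components of $\Delta$ and of $E$, the basis of $V_m$, the morphism $\alpha:X\to A$, all endomorphisms of $A$, and finitely many divisors whose classes generate $N$. Let $k_1$ be the separable closure of $k_0$ in $k$.

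Put $h=[G_0:B(k)]$. Choose $e$ such that every nilpotent local section of $\cO_{\cG^0}$ has zero $p^e$-th power; this is possible because $\cG^0$ is of finite type. Neither $h$ nor $e$ depends on the element $g\in G$ considered below.
\smallskip

--- \emph{The matrix $\rho(g)$ has at most $h$ conjugates under $\Aut(k/k_0)$ }:
\smallskip

An element $\sigma\in\Aut(k/k_0)$ acts on $G$, say by $g\mapsto{}^\sigma g$, and $\rho({}^\sigma g)=\sigma(\rho(g))$. It also acts on $\Lambda$, compatibly with the action of $G$. By the choice of $k_0$ its action on $\Lambda$ is trivial. So ${}^\sigma g\in G_0\,g$. By (3.2) b), $\rho$ takes at most $h$ values on this coset.
\smallskip

--- \emph{The entries of $\rho(g)$ lie in $k_2=k_1^{1/p^e}$ }:
\smallskip

Choose a divisor $L$ defined over $k_0$ with $[L]=g^*[H]$. By (3.5) and flat base change, $\cF_L$ is defined over $k_0$, hence so are $\varphi_L$ and $Y_L$. By $(\dagger)$, $\varphi_L$ is a local isomorphism at the generic point of each $\Delta_i$. The birational transform $\Delta_i^L\subset Y_L$ is again defined over $k_0$. The same holds for $\varphi_H$, $Y$ and $\Delta_i^Y$.

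Let $I$ be the $k_1$-scheme of isomorphisms $Y_L\to Y$ which carry each $\Delta_i^L$ onto $\Delta_i^Y$. By $(\dagger)$, $g$ defines a point of $I(k)$, and $b\mapsto bg$ is an isomorphism of schemes from $\cG$ onto $I_k$. Let $I^0$ be the connected component of $I$ through which this point factors. It is geometrically connected, since $k_1$ is separably closed. So $I^0_k=\cG^0g$.

Let $I'$ be the schematic image of the relative Frobenius morphism $I^0\to(I^0)^{(p^e)}$. Its formation commutes with field extension. Over $k$, its structure sheaf is isomorphic to the sheaf of $p^e$-th powers in $\cO_{\cG^0}$, which is reduced by the choice of $e$. So $I'$ is non-empty, of finite type and geometrically reduced over the separably closed field $k_1$. It therefore has a $k_1$-point.

A $k_1$-point of $(I^0)^{(p^e)}$ is the same thing as a $k_2$-point of $I^0$. Hence there is $b\in\cG^0(k)=B(k)$ such that the birational map $bg$ is defined over $k_2$. By (3.2) b), $\rho(g)=\rho(bg)$, and this matrix has entries in $k_2$.
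\smallskip

--- \emph{The entries of the $\rho(g)$ lie in a finite set }:
\smallskip

Let $S_0$ be a normal projective integral $\mathbf{F}_p$-scheme with function field $k_0$. Let $M_0$ be the sum of the polar divisors of the non-zero elements of $\Sigma$.

Let $z$ be an entry of $\rho(g)$. By the two previous steps, $z^{p^e}$ is separable of degree $\leq h$ over $k_0$. Its conjugates are $p^e$-th powers of entries of matrices $\rho({}^\sigma g)$. The absolute value of $k_0$ attached to a prime divisor of $S_0$ extends to $k$, so (2.4) bounds all these conjugates. It follows that the coefficients of the minimal polynomial of $z^{p^e}$ lie in
\[H^0(S_0,\cO_{S_0}(hp^eM_0)).\]
This is a finite set, independent of $g$. So there are only finitely many possibilities for $z$.
\end{proof}

4.4. \emph{Proof of} (4.1).
\smallskip

We argue by induction on $n=\dim X$, the case $n=0$ being trivial. We may assume that $W\neq 0$. The passage to a boundary component by residues is modelled on the arguments of \cite{FG} and \cite{HX}, with (2.2) in place of the minimal model program.
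\smallskip

--- \emph{Case where every form in $W$ has poles of order $<m$ along $D$ }:
\smallskip

This includes the case $D=0$. By (2.3) we may replace $X$ by a blow-up on which $(X,\Delta_W)$ is a smooth terminal pair. For exceptional $v$ we then have $a_W(v)\geq a_{\Delta_W}(v)>1$. So the $v$ with $a_W(v)<1$ are exactly the components of $\Delta_W$.

As $a_W$ is invariant under $\Gamma$, the group $\Gamma$ permutes these components. A subgroup of finite index of $\Gamma$ thus lies in $G(X,\Delta_W)$. Since $W\subset H^0(X,m(K_X+\Delta_W))$, the assertion follows from (4.3).
\smallskip

--- \emph{Case where $D\neq 0$ and $\Res_S$ is injective on $W$ for no component $S$ of $D$ }:
\smallskip

For $j\geq 1$ let $W^j$ be the span of the products of $j$ elements of $W$, and put
\[W_j=\{\eta\in W^j:\ \ord_v\eta>-jm\ \text{ for all }v\}.\]
This space is stable under $\Gamma$. By $(*)$ and (2.1), it consists of the elements of $W^j$ whose poles along $D$ have order $<jm$. So the first case applies to it.

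Let $r$ be the number of components of $D$. For each of them choose a non-zero form in $W$ with zero residue, and let $\eta_0$ be the product of these forms. Then $\eta_0\in W_r$ and $\eta_0W\subset W_{r+1}$. A subgroup of finite index of $\Gamma$ acts trivially on both $W_r$ and $W_{r+1}$. It fixes $\eta_0$ and $\eta_0\eta$ for every $\eta\in W$, so it acts trivially on $W$.
\smallskip

--- \emph{Case where $\Res_S$ is injective on $W$ for some component $S$ of $D$ }:
\smallskip

Put $W_S=\Res_SW\subset H^0(S,m(K_S+D_S))$. By induction, the stabilizer of $W_S$ in $\Bir(S)$ acts on $W_S$ through a finite group $\Phi$. We regard $\Phi$ as a subgroup of $\mathrm{GL}(W)$ by means of $\Res_S$.

Let $g\in\Gamma$ and $v=g(S)$. For non-zero $\eta\in W$ we have $\ord_v\eta=\ord_S\,g^*\eta=-m$. By $(*)$,
\[v(\tfrac1m\dv\eta+D)+a_D(v)=0.\]
Both terms are $\geq 0$, so $a_D(v)=0$. By (2.2), the centre of $v$ is a stratum $Z=Z(g)$.

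The map $g^*$ induces an isomorphism $k(v)\to k(S)$ which carries $\Res_v\eta$ to $\Res_S\,g^*\eta$. Composing it with the isomorphism of (2.2), we get a $k$-isomorphism $\psi_g:F_Z\to k(S)$ and a sign $\epsilon_g$ such that
\[\psi_g(r_Z(\eta))=\epsilon_g\,\Res_S\,g^*\eta\qquad\text{for all }\eta\in W.\]

Suppose that $g,g'\in\Gamma$ and $Z(g)=Z(g')$. Then $\psi_{g'}\psi_g^{-1}$ is a $k$-automorphism of $k(S)$ which sends $\Res_S\,g^*\eta$ to $\epsilon_g\epsilon_{g'}\,\Res_S\,g'^*\eta$ for all $\eta\in W$. It therefore stabilizes $W_S$, and $g'^*(g^*)^{-1}\in\pm\Phi$ in $\mathrm{GL}(W)$. As $D$ has finitely many strata, the operators $g^*$ lie in finitely many cosets of the finite group $\pm\Phi$.
\begin{flushright}
$\square$
\end{flushright}

4.5. \emph{Proof of} (4.2).
\smallskip

By $(*)$, for a projective log canonical pair $(X,\Delta)$ the space $W=H^0(X,m(K_X+\Delta))$ consists of the $m$-forms with $\ord_v\eta\geq m(a_\Delta(v)-1)$ for all $v$. So it is stable under $\Bir(X,\Delta)$. Let $X'\to X$ be a log resolution, and let $D$ be the reduced sum of the exceptional divisors and of the strict transforms of the components of $\Delta$. Since $a_\Delta\geq 0$, we have $W\subset H^0(X',m(K_{X'}+D))$. Thus b) follows from (4.1). In dimension $\leq 3$, projective log resolutions exist by \cite{CP}.

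By $(*)$ and (2.1), $H^0(X,m(K_X+D))$ consists of the $m$-forms with $\ord_v\eta\geq -m$ for all $v$ and $\ord_v\eta\geq 0$ for all $v$ having a centre on $X-D$. Proper birational self-maps of $X-D$ preserve these conditions, so c) follows from (4.1). Assertion a) is the case $D=0$ of c).
\begin{flushright}
$\square$
\end{flushright}

4.6. \emph{Question }:
\smallskip

In dimension $\geq 4$, can (4.2) b) be proved without assuming a log resolution, and the Jordan property in (3.3) without assuming a smooth projective model?
\smallskip

\bibliographystyle{amsplain}

\begin{thebibliography}{99}

\bibitem{BLR}
S.~Bosch, W.~L\"{u}tkebohmert, M.~Raynaud.
\newblock N\'{e}ron models.
\newblock \emph{Ergebnisse der Mathematik und ihrer Grenzgebiete}, 21, 1990.

\bibitem{CS}
Y.~Chen, C.~Shramov.
\newblock Automorphisms of surfaces over fields of positive characteristic.
\newblock arXiv:2106.15906.

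\bibitem{CP}
V.~Cossart, O.~Piltant.
\newblock Resolution of singularities of threefolds in positive characteristic, I and II.
\newblock \emph{Journal of Algebra}, 320, 2008, and 321, 2009.

\bibitem{das}
O.~Das.
\newblock Finiteness of log minimal models and nef curves on $3$-folds in characteristic $p>5$.
\newblock arXiv:1711.10901.

\bibitem{fujino}
O.~Fujino.
\newblock Abundance theorem for semi log canonical threefolds.
\newblock \emph{Duke Mathematical Journal}, 102, 2000.

\bibitem{FG}
O.~Fujino, Y.~Gongyo.
\newblock Log pluricanonical representations and the abundance conjecture.
\newblock \emph{Compositio Mathematica}, 150, 2014.

\bibitem{FX}
O.~Fujino, J.~Xu.
\newblock Remarks on log pluricanonical representations.
\newblock arXiv:2501.16568.

\bibitem{FL}
M.~Fulger, B.~Lehmann.
\newblock Zariski decompositions of numerical cycle classes.
\newblock \emph{Journal of Algebraic Geometry}, 26, 2017.

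\bibitem{HX}
C.~Hacon, C.~Xu.
\newblock On finiteness of $B$-representations and semi-log canonical abundance.
\newblock arXiv:1107.4149.

\bibitem{hanamura}
M.~Hanamura.
\newblock Structure of birational automorphism groups, I: non-uniruled varieties.
\newblock \emph{Inventiones Mathematicae}, 93, 1988.

\bibitem{KM}
J.~Koll\'{a}r, S.~Mori.
\newblock Birational geometry of algebraic varieties.
\newblock \emph{Cambridge Tracts in Mathematics}, 134, 1998.

\bibitem{MRS}
A.~Merici, K.~R\"{u}lling, S.~Saito.
\newblock Birational and $\mathbf{A}^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields.
\newblock arXiv:2605.22046.

\bibitem{MM}
Y.~Miyaoka, S.~Mori.
\newblock A numerical criterion for uniruledness.
\newblock \emph{Annals of Mathematics}, 124, 1986.

\bibitem{nakayama}
N.~Nakayama.
\newblock Zariski-decomposition and abundance.
\newblock \emph{MSJ Memoirs}, 14, 2004.

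\bibitem{popov}
V.~L.~Popov.
\newblock Birational splitting and algebraic group actions.
\newblock arXiv:1502.02167.

\bibitem{PS}
Yu.~Prokhorov, C.~Shramov.
\newblock Jordan property for groups of birational selfmaps.
\newblock \emph{Compositio Mathematica}, 150, 2014.

\bibitem{qin}
S.~Qin.
\newblock Abundance for semi log canonical threefolds in positive characteristic.
\newblock arXiv:2611.35857.

\bibitem{temkin}
M.~Temkin.
\newblock Metrization of differential pluriforms on Berkovich analytic spaces.
\newblock \emph{Nonarchimedean and Tropical Geometry}, Simons Symposia, 2016.

\bibitem{ueno}
K.~Ueno.
\newblock Classification theory of algebraic varieties and compact complex spaces.
\newblock \emph{Lecture Notes in Mathematics}, 439, 1975.

\end{thebibliography}

\end{document}
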